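\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Om}{\mathbf{\Omega}}
\newcommand{\one}{\mathbf{1}}

\title[Cubic partial sums on Vilenkin groups]{A Carleson theorem for cubic partial sums on arbitrary Vilenkin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C10, 42B25, 43A50}

\begin{document}

\begin{abstract}
We prove $L^p$ bounds, $1<p<\infty$, for the maximal operator of cubic partial sums of $d$-dimensional Vilenkin--Fourier series, uniformly over all Vilenkin groups. For $d=1$ this extends the Carleson--Hunt theorem to unbounded Vilenkin groups. For $d\ge2$ it gives almost everywhere convergence of the cubic partial sums of multiple Walsh series in the range $1<p<2$.
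\end{abstract}

\maketitle

\section{Introduction}

This paper settles two convergence problems for Walsh and Vilenkin series. Both concern maximally modulated operators whose single scale pieces are rough. One step of our approach resembles a device that Becker \cite{Be} used for singular integrals on the paraboloid.

We begin with the setting. Let $(m_k)_{k\ge0}$ be any sequence of integers $m_k\ge2$, and put $M_0=1$, $M_{k+1}=m_kM_k$. Equip $G=\prod_k\Z_{m_k}$ with the uniform product probability measure. Write $e(t)=e^{2\pi it}$, and let
$$
\rho_k(x)=u_k(x_0,\dots,x_{k-1})\,e(x_k/m_k),
$$
where the $u_k$ are arbitrary functions of modulus one. For $n=\sum_kn_kM_k$ with $0\le n_k<m_k$ put $\psi_n=\prod_k\rho_k^{n_k}$. We call the orthonormal basis $(\psi_n)_{n\ge0}$ a \emph{Vilenkin system}. It is \emph{bounded} if $\sup_km_k<\infty$.

If $u_k=1$, the $\psi_n$ are the characters of $G$, and if also $m_k=2$, they are the Walsh--Paley functions. The factors $u_k$ allow for the characters of the other compact totally disconnected metrizable abelian groups, in Vilenkin's enumeration \cite{Vi}.

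For $x=(x^1,\dots,x^d)\in G^d$ let $\psi_\xi(x)=\prod_i\psi_{\xi_i}(x^i)$. The cubic partial sums of $f\in L^1(G^d)$ are
$$
S_nf=\sum_{0\le\xi_1,\dots,\xi_d<n}\langle f,\psi_\xi\rangle\,\psi_\xi .
$$

\begin{theorem}\label{main}
Let $d\ge1$ and $1<p<\infty$. There is a constant $C=C(d,p)$ such that for every Vilenkin system and every $f\in L^p(G^d)$
$$
\big\|\sup_n|S_nf|\big\|_{L^p(G^d)}\le C\|f\|_{L^p(G^d)} .
$$
In particular, $S_nf\to f$ almost everywhere.
\end{theorem}

\subsection{Motivation}
The theorem of Carleson \cite{Ca} and Hunt \cite{Hu} was carried over to Walsh series by Billard \cite{Bi} and Sj\"olin \cite{Sj}, and to bounded Vilenkin systems by Gosselin \cite{Go} in 1973. The first problem is whether Gosselin's boundedness hypothesis can be removed. To our knowledge this was open even for $p=2$. The case $d=1$ of Theorem \ref{main} removes it.

The second problem concerns several variables. Fefferman \cite{Fe1} proved that cubic, and more generally polygonal, partial sums of trigonometric series converge almost everywhere for all $p>1$. He projects onto the cones on which one frequency variable is largest, and applies the one dimensional theorem on each cone. For Walsh series this works when $p=2$. For other $p$ the cone projections are unbounded, and Harris \cite{Ha} showed that polygonal sums can indeed diverge almost everywhere when $p<2$. To our knowledge, the question for cubes and $1<p<2$ remained open, already for double Walsh series. Theorem \ref{main} answers it.

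\subsection{Modulation symmetries}
After conjugation by $\psi_n(x^1)\cdots\psi_n(x^d)$, the operator $S_n$ becomes a product of $d$ sums of martingale differences. So $\sup_n|S_nf|$ is a maximally modulated operator, with modulation frequencies confined to the diagonal.

Its piece of scale $k$ is rough for two reasons. In the digit $x_k$ it is a Dirichlet kernel on $\Z_{m_k}$, whose $L^1$ norm can be of size $\log m_k$. Moreover, if $d\ge2$, it involves arbitrarily fine scales in the other variables. The operators in \cite{Be} present a similar picture: the modulations lie in a subspace, and the single scale kernels are singular measures.

\subsection{Previous results}
For unbounded systems, convergence of $S_nf$ in $L^p(G)$ norm is due to Young \cite{Yo1}, and independently to Schipp and to Simon. Almost everywhere convergence was known for lacunary subsequences, by Young \cite{Yo2}, and for Fej\'er means, by G\'at \cite{Ga}. Martingale proofs of the bounded case were given by Schipp and Weisz \cite{SW}, see also \cite{PSTW}. We refer to \cite{SWS} for background.

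Becker's theorem belongs to the program of Pierce and Yung \cite{PY} on maximally modulated Radon transforms, and has since been extended by Hsu and Lie \cite{HL}. Like \cite{Be}, we work with trees and antichains, but we use none of the results of these papers.

\subsection{Overview of the proof of Theorem \ref{main}}
We write $S_n$ as a sum of model operators, and estimate these by an induction over sets of variables. The estimate for one model operator has three steps.

\subsubsection{Trees: A square function for the rough part}
The idea, which has an analogue in \cite{Be}, is to split each single scale piece into a part that is smooth at its scale and a remainder with cancellation. All remainders are then placed in one square function, which sums over scales \emph{and} modulation frequencies. Our version of the splitting is \eqref{split}. In \cite{Be} the sum over frequencies converges because of curvature. We have no such decay, and instead stop each frequency at a suitable time. The square function is estimated with the vector valued trigonometric Carleson--Hunt theorem, applied to all digits at once.

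\subsubsection{Tree selection}
Whenever frequency intervals merge, only the frequency with the largest accumulated weight continues. This is a form of the heavy path decomposition of Sleator and Tarjan \cite{ST}. The weight involves the very quantity to be estimated, which is absorbed at the end. The outcome, a bound for partial sums in terms of antichains of coefficients, is in the spirit of Schipp's tree martingale inequalities \cite{SWS,SW}.

\subsubsection{Antichains}
We use the cone projections of \cite{Fe1} only on $L^2$, to count large coefficients. The largest coefficient is bounded on every $L^p$ by the induction hypothesis. Interpolation combines the two facts.

\subsection{Limitations and further questions}
Theorem \ref{main} fails for $p=1$ already for Walsh series \cite{SWS}. Our constants grow as $p\to1$, and we have not tried to find endpoint estimates. We also do not treat variation norms in $n$. The trigonometric theorem is a necessary input, since Theorem \ref{main} implies it upon letting $m_0\to\infty$.

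\section{Reduction to model operators}

By monotone convergence we may fix $K$ and restrict the supremum to $0\le n<M_K$. Implicit constants never depend on $K$ or on the Vilenkin system.

For $0\le l\le K$ let $\Om_l$ be the set of integer intervals $[aM_l,(a+1)M_l)$ contained in $\omega_*=[0,M_K)$, and let $\Om=\bigcup_l\Om_l$. The \emph{children} of $\omega\in\Om_{l+1}$ are the intervals in $\Om_l$ that it contains. Let $\omega_l(n)$ be the interval in $\Om_l$ containing $n$, and put
$$
n^{(l)}=\min\omega_l(n),\qquad L_k(n)=[n^{(k+1)},n^{(k)}) .
$$
Thus $n^{(0)}=n$ and $n^{(K)}=0$, and $L_k(n)$ is the union of the children of $\omega_{k+1}(n)$ to the left of $\omega_k(n)$.

An \emph{antichain} is a collection of pairwise disjoint intervals in $\Om$. For a family of functions $a=(a_\omega)_{\omega\in\Om}$ define pointwise
$$
V_r(a;\omega)=\max_{\mathbf A}\Big(\sum_{\omega'\in\mathbf A}|a_{\omega'}|^r\Big)^{1/r},\qquad V_r(a)=V_r(a;\omega_*),
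$$
where $\mathbf A$ ranges over antichains of subintervals of $\omega$. This is nonincreasing in $r$, and $V_\infty(a)=\max_\omega|a_\omega|$.

Let $[d]=\{1,\dots,d\}$ and $E\subset[d]$. Denote by $\Pi^E_J$ the projection onto the frequencies $\xi$ with $\xi_i\in J$ for all $i\in E$. In particular, $\Pi^\emptyset_J$ is the identity. Let $\F^E_k$ be the $\sigma$-algebra generated by the digits $x^i_j$ with $i\in E$ and $j<k$, together with all variables $x^i$, $i\notin E$. Let $\E^E_k$ be the corresponding conditional expectation, and let $\Psi^E_n=\prod_{i\in E}\psi_n(x^i)$.

The $\psi_j$ with $j<M_k$ span the functions of the first $k$ digits, and $\psi_{n^{(k)}+j}=\psi_{n^{(k)}}\psi_j$ for these $j$. Hence
\begin{equation}\label{proj}
\Pi^E_{\omega_k(n)}g=\Psi^E_n\,\E^E_k\big(\overline{\Psi^E_n}\,g\big).
\end{equation}
So for $\omega\in\Om_k$, the function $|\Pi^E_\omega g|$ is $\F^E_k$-measurable and at most $\E^E_k|g|$, and $\Pi^E_\omega$ commutes with multiplication by $\F^E_k$-measurable functions.

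For disjoint $A,B\subset[d]$ with $A\neq\emptyset$ define
$$
T^{A,B}_k(n)=\Pi^A_{L_k(n)}\,\Pi^B_{\omega_k(n)}\,\Pi^{(A\cup B)^c}_{[0,n^{(k+1)})}f,\qquad 0\le k<K .
$$
This depends on $n$ only through $\omega_k(n)$. Our model operators are the local maxima
$$
Y^{A,B}_\omega=\max_{n\in\omega}\Big|\sum_{k<l}T^{A,B}_k(n)\Big|,\qquad\omega\in\Om_l .
$$
Since $[0,n^{(k)})$ is the disjoint union of $[0,n^{(k+1)})$ and $L_k(n)$, we have
\begin{equation}\label{expand}
\Pi^E_{[0,n^{(k)})}-\Pi^E_{[0,n^{(k+1)})}=\sum_{\emptyset\ne A\subset E}\Pi^A_{L_k(n)}\Pi^{E\setminus A}_{[0,n^{(k+1)})} .
\end{equation}
Taking $E=[d]$ and summing in $k$ gives $\max_{n<M_K}|S_nf|\le\sum_{A\ne\emptyset}Y^{A,\emptyset}_{\omega_*}$. Therefore the maximal inequality in Theorem \ref{main} follows from the next statement.

\begin{theorem}\label{model}
For every $1<p<\infty$ and all $A,B$ as above there is $r=r(d,p)<\infty$ such that
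$$
\|V_r(Y^{A,B})\|_p\lesssim_{d,p}\|f\|_p .
$$
\end{theorem}

The convergence statement in Theorem \ref{main} then follows, because finite linear combinations of the $\psi_\xi$ are dense in $L^p$.

\section{Outline of the proof of Theorem \ref{model}}

Fix $A$ and $B$, and let $D=A\cup B$. We omit the superscript $D$ on $\Pi,\Psi,\F,\E$, and the superscript $A,B$ on $T,Y$. Define the \emph{coefficients}
$$
g_\omega=\Pi_\omega\,\Pi^{D^c}_{[0,\min\omega)}f,\qquad\omega\in\Om .
$$
Then
$$
T_k(n)=\Pi^A_{L_k(n)}\Pi^B_{\omega_k(n)}\,g_{\omega_{k+1}(n)} .
$$
By \eqref{expand}, the coefficients at consecutive levels are related by
\begin{equation}\label{defect}
U_k(n):=g_{\omega_k(n)}-\Pi_{\omega_k(n)}g_{\omega_{k+1}(n)}=\sum_{\emptyset\ne A'\subset D^c}T^{A',D}_k(n).
\end{equation}
We set
\begin{equation}\label{Z}
Z_\omega:=\max_{n\in\omega}\Big|\sum_{k<l}U_k(n)\Big|\le\sum_{\emptyset\ne A'\subset D^c}Y^{A',D}_\omega,\qquad\omega\in\Om_l .
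\end{equation}
Note that $U_k$ and $Z$ vanish if $D=[d]$. This is always the case when $d=1$.

Given a frequency $\theta\in\omega_*$, we split a coefficient into a smooth part and a remainder:
\begin{equation}\label{split}
g_{\omega_{k+1}(\theta)}=\Pi_{\omega_k(\theta)}g_{\omega_{k+1}(\theta)}+\Delta_k(\theta).
\end{equation}
To the remainder we associate the single scale maximal function
$$
R_k(\theta)=\max_{n\in\omega_{k+1}(\theta)}\big|\Pi^A_{L_k(n)}\Pi^B_{\omega_k(n)}\Delta_k(\theta)\big| .
$$
Each projection $\Pi^A_{L_k(n)}\Pi^B_{\omega_k(n)}$ either fixes or annihilates the smooth part. It annihilates it if $n=\theta$, because $A\ne\emptyset$. Hence
\begin{align}
|T_k(n)|&\le R_k(\theta)+|\Delta_k(\theta)|+|g_{\omega_{k+1}(\theta)}|,\qquad n\in\omega_{k+1}(\theta),\label{entry}\\
|T_k(\theta)|&\le R_k(\theta).\label{own}
\end{align}
Both $\Delta_k(\theta)$ and $T_k(\theta)$ are fixed by $\Pi_{\omega_{k+1}(\theta)}$ and annihilated by $\Pi_{\omega_k(\theta)}$. By \eqref{proj}, this means that
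\begin{equation}\label{mds}
\E_k\big(\overline{\Psi_\theta}\Delta_k(\theta)\big)=\E_k\big(\overline{\Psi_\theta}T_k(\theta)\big)=0,
\end{equation}
and that the two functions inside the expectations are $\F_{k+1}$-measurable. The function $R_k(\theta)$ is $\F_{k+1}$-measurable as well.

A \emph{tree} is a frequency $\theta$ together with a stopping time $\tau_\theta$, that is, a function with values in $\{0,\dots,K\}$ such that $\{\tau_\theta>k\}\in\F_k$ for all $k$. Its \emph{size} at level $l$ is the $\F_l$-measurable function
\begin{multline*}
N_{\theta,l}=\max_{j\le\min(l,\tau_\theta)}\Big(\Big|\sum_{k<j}T_k(\theta)\Big|+\Big|\sum_{k<j}\Delta_k(\theta)\Big|\Big)\\
+\Big(\sum_{k<\min(l,\tau_\theta)}R_k(\theta)^2\Big)^{1/2}.
\end{multline*}
We also write
$$
N_\theta=N_{\theta,K},\qquad F_\theta=\sum_{k<\tau_\theta}\Delta_k(\theta).
$$

Theorem \ref{model} is deduced in Section \ref{secLp} from the following three propositions.

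\begin{proposition}\label{select}
Let $1\le r<\infty$ and $q=2r$. There are stopping times $\tau_\theta$, $\theta\in\omega_*$, such that the function $W=V_q(g)^q+\sum_\theta N_\theta^q$ satisfies pointwise
\begin{align}
V_q(Y)&\lesssim_r W^{1/q},\label{sel1}\\
\Big(\sum_\theta|F_\theta|^q\Big)^{1/q}&\lesssim_r W^{1/(2q)}\big(V_r(g)+V_r(Z)\big)^{1/2}.\label{sel2}
\end{align}
\end{proposition}

\begin{proposition}\label{antichain}
We have $\|V_3(g)\|_{2,\infty}\lesssim_d\|f\|_2$.
\end{proposition}

\begin{proposition}\label{tree}
Let $1<p,q<\infty$. For any stopping times $\tau_\theta$,
$$
\Big\|\Big(\sum_\theta N_\theta^q\Big)^{1/q}\Big\|_p\lesssim_{d,p,q}\Big\|\Big(\sum_\theta|F_\theta|^q\Big)^{1/q}\Big\|_p .
$$
\end{proposition}

\section{Tree selection: Proof of Proposition \ref{select}}

We construct the stopping times level by level. We arrange that at every point $x$, each $\omega\in\Om_l$ contains exactly one frequency $\theta$ with $\tau_\theta\ge l$. We denote this frequency by $\theta(\omega)$. For $l=0$ there is nothing to do.

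Suppose that the events $\{\tau_\theta>k\}\in\F_k$ have been defined for $k<l$. They determine $\min(l,\tau_\theta)$, and hence the $\F_l$-measurable \emph{weights}
$$
W_\omega=V_q(g;\omega)^q+\sum_{\theta\in\omega}N_{\theta,l}^q,\qquad\omega\in\Om_l .
$$
If $l<K$, then among the children of each interval in $\Om_{l+1}$ we call the leftmost one of maximal weight \emph{heavy}, and all others \emph{light}. We declare that $\tau_\theta>l$ exactly if $\theta=\theta(\omega)$ for a heavy $\omega\in\Om_l$. This event belongs to $\F_l$. The frequency that survives to the last level has $\tau_\theta=K$.

We have $W_{\omega_*}=W$. The weight of an interval is at least the sum of the weights of its children. Therefore
\begin{equation}\label{super}
\sum_{\omega\in\mathbf A}W_\omega\le W\quad\text{for every antichain }\mathbf A,
\end{equation}
and
\begin{equation}\label{half}
W_\omega\le\tfrac12W_{\omega'}\quad\text{if $\omega$ is light and }\omega\subsetneq\omega' .
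\end{equation}
In the rest of this section we work at a fixed point $x$.

\begin{lemma}\label{path}
For all $\omega\in\Om$ we have $Y_\omega\lesssim_qW_\omega^{1/q}$.
\end{lemma}

\begin{proof}
Let $n\in\omega\in\Om_l$. Let $k_1<\dots<k_s$ be the levels $k<l$ for which $\omega_k(n)$ is light, and put $k_0=-1$, $k_{s+1}=l$. For $0\le i\le s$ let
$$
\omega^i=\omega_{k_{i+1}}(n),\qquad\theta_i=\theta(\omega^i),\qquad N^i=N_{\theta_i,k_{i+1}} .
$$
Then $\tau_{\theta_i}\ge k_{i+1}$. Since $\omega_k(n)$ is heavy for $k_i<k<k_{i+1}$, we have $\theta_i\in\omega_k(n)$ whenever $k_i<k\le k_{i+1}$. Consequently
$$
\Big|\sum_{k_i<k<k_{i+1}}T_k(n)\Big|=\Big|\sum_{k_i<k<k_{i+1}}T_k(\theta_i)\Big|\le2N^i .
$$
For $i\ge1$ we apply \eqref{entry} with $k=k_i$ and $\theta=\theta_i$, and obtain
$$
|T_{k_i}(n)|\le3N^i+V_q(g;\omega^i).
$$
Both $N^i$ and $V_q(g;\omega^i)$ are at most $W_{\omega^i}^{1/q}$. The intervals $\omega^0,\dots,\omega^{s-1}$ are light and $\omega^s=\omega$, so \eqref{half} gives $W_{\omega^i}\le2^{i-s}W_\omega$. Thus
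$$
\Big|\sum_{k<l}T_k(n)\Big|\le6\sum_{i=0}^s2^{(i-s)/q}\,W_\omega^{1/q}\lesssim_qW_\omega^{1/q}.\qedhere
$$
\end{proof}

Lemma \ref{path} and \eqref{super} prove \eqref{sel1}.

We turn to \eqref{sel2}. Let $\omega(\theta)=\omega_{\tau_\theta}(\theta)$. This interval is light or equal to $\omega_*$, and the map $\theta\mapsto\omega(\theta)$ is injective. By \eqref{half}, for each $j\in\Z$ the intervals $\omega(\theta)$ with $\theta$ in
$$
\Theta_j=\{\theta:2^j<W_{\omega(\theta)}\le2^{j+1}\}
$$
form an antichain.

From \eqref{defect} and \eqref{split} we get $\Delta_k(\theta)=g_{\omega_{k+1}(\theta)}-g_{\omega_k(\theta)}+U_k(\theta)$. Summing over $k<\tau_\theta$ yields
$$
|F_\theta|\le|g_{\omega(\theta)}|+|g_{\{\theta\}}|+Z_{\omega(\theta)} .
$$
Hence, with $V=2V_r(g)+V_r(Z)$,
$$
\sum_{\theta\in\Theta_j}|F_\theta|^r\le V^r .
$$
On the other hand $|F_\theta|^{2r}\le W_{\omega(\theta)}$, by the definitions of size and weight. In particular, $F_\theta=0$ if $\theta$ lies in no $\Theta_j$. We conclude that
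$$
\sum_\theta|F_\theta|^{2r}\le\sum_{j:\,2^j<W}2^{(j+1)/2}\sum_{\theta\in\Theta_j}|F_\theta|^r\lesssim W^{1/2}V^r .
$$
Taking $q$-th roots gives \eqref{sel2}. \qed

\section{Antichains: Proof of Proposition \ref{antichain}}

We first record the standard counting estimate for large coefficients.

\begin{lemma}\label{count}
Let $\emptyset\ne E\subset[d]$, let $h\in L^2(G^d)$, and put $a_\omega=\Pi^E_\omega h$. Then $\|V_3(a)\|_{2,\infty}\le3\|h\|_2$.
\end{lemma}

\begin{proof}
Let $\lambda>0$. Let $H_\omega$ be the set of points at which $\omega$ is a minimal interval with $|a_\omega|>\lambda$, and let $\nu_\lambda=\sum_\omega\one_{H_\omega}$. At each point, an antichain contains at most $\nu_\lambda$ intervals with $|a_\omega|>\lambda$.

If $\omega\in\Om_l$ then $H_\omega\in\F^E_l$, so $\one_{H_\omega}\Pi^E_\omega=\Pi^E_\omega\one_{H_\omega}$ is an orthogonal projection. These projections are mutually orthogonal: for two different intervals, either the intervals or the sets $H_\omega$ are disjoint. By Bessel's inequality,
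$$
\lambda^2\int\nu_\lambda\le\sum_\omega\|\one_{H_\omega}\Pi^E_\omega h\|_2^2\le\|h\|_2^2 .
$$

Now let $t>0$. By Doob's inequality, the set where $\max_l\E^E_l|h|>t$ has measure at most $t^{-2}\|h\|_2^2$. Outside of this set all $|a_\omega|$ are at most $t$, and so
$$
V_3(a)^3\le\sum_{j\ge0}(2^{-j}t)^3\,\nu_{2^{-j-1}t}.
$$
The integral of the right hand side is at most $8t\|h\|_2^2$. Chebyshev's inequality gives $|\{V_3(a)>t\}|\le9t^{-2}\|h\|_2^2$.
\end{proof}

Fix $i\in D$. Let $h$ be the orthogonal projection of $f\in L^2$ onto the cone of frequencies $\xi$ with $\xi_j<\xi_i$ for all $j\notin D$. If $\xi_i\in\omega$, then
$$
\one_{\xi_j<\min\omega}=\one_{\xi_j<\xi_i}\,(1-\one_{\xi_j\in\omega}).
$$
Multiplying these identities over $j\notin D$, we find
$$
g_\omega=\sum_{D\subset E\subset[d]}(-1)^{|E\setminus D|}\,\Pi^E_\omega h .
$$
Since $\|h\|_2\le\|f\|_2$, Proposition \ref{antichain} follows from Lemma \ref{count}. \qed

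\section{Trees: Proof of Proposition \ref{tree}}

\subsection{Known inequalities}
Let $X=\ell^q(\ell^2)$ be the space of arrays with norm
$$
\|v\|_X=\Big(\sum_\theta\Big(\sum_k|v_{\theta,k}|^2\Big)^{q/2}\Big)^{1/q}.
$$
It is a UMD space. Operators act on $X$-valued functions entry by entry. We use three known results, in which the constants depend only on $p,q\in(1,\infty)$.

\begin{enumerate}
\item[(a)] The Hardy--Littlewood maximal operator, the Riesz projection, and the Carleson operator $w\mapsto\sup_N|\sum_{|j|\le N}\hat w(j)e(j\,\cdot)|$ are bounded on $L^p(\T;X)$. This follows from their $A_p$ weighted bounds, due to Hunt and Young \cite{HY} for the Carleson operator, by two applications of Rubio de Francia's extrapolation theorem \cite{CMP}.
\item[(b)] For finitely many finite martingale difference sequences $(d_{\theta,k})_k$ with respect to a common filtration, the $L^p(\ell^q_\theta)$ norms of
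$$
\Big|\sum_kd_{\theta,k}\Big|,\qquad\max_j\Big|\sum_{k<j}d_{\theta,k}\Big|,\qquad\Big(\sum_k|d_{\theta,k}|^2\Big)^{1/2}
$$
are comparable. These are the $\ell^q$-valued Doob and Burkholder inequalities, see \cite{HNVW,VY}.
\item[(c)] Let $(d_k)$ and $(d_k')$ be finite $X$-valued martingale difference sequences with respect to a common filtration. Suppose that for each $k$, the differences $d_k$ and $d_k'$ have the same conditional distribution given the preceding $\sigma$-algebra. Then $\|\sum_kd_k\|_{L^p(X)}$ and $\|\sum_kd'_k\|_{L^p(X)}$ are comparable. This is the theorem of McConnell \cite{Mc} and Hitczenko on tangent sequences, see \cite[Section 4.4]{HNVW}.
\end{enumerate}

\subsection{Single scale estimates}
For integers $a\ge0$ let $J_a=[0,a)^A\times\{a\}^B\subset\Z^D$. For a trigonometric polynomial $P$ on $\T^D$, and for a function $w$ on $\Z_m^D$, define
\begin{align*}
\mathcal CP(y)&=\sup_{a\ge0}\Big|\sum_{j\in J_a}\hat P(j)e(j\cdot y)\Big|,\\
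\mathcal C_mw(z)&=\max_{0\le a<m}\Big|\sum_{j\in J_a}\hat w(j)e(j\cdot z/m)\Big|,
\end{align*}
where $\hat w(j)=m^{-|D|}\sum_zw(z)e(-j\cdot z/m)$. The following lemma is Fefferman's argument \cite{Fe1}.

\begin{lemma}\label{torus}
The operator $\mathcal C$ is bounded on $L^p(\T^D;X)$.
\end{lemma}

\begin{proof}
The projection onto a single frequency in the variables $B$ is dominated by the average of the absolute value over these variables. By Minkowski's inequality we may therefore assume that $B=\emptyset$.

Partition $\Z_{\ge0}^A$ into the cones $\Gamma_i$, $i\in A$, where $j\in\Gamma_i$ if $i$ is the first index at which $j$ is maximal. Each $\Gamma_i$ is an intersection of half spaces of the form $\{j_l\ge0\}$ or $\{j_l\le j_i\}$, and of complements of half spaces $\{j_i\le j_l\}$. After an automorphism of $\T^A$, the projection onto any of these half spaces is a Riesz projection in one variable. By (a), the projection $P_i$ of $P$ onto $\Gamma_i$ satisfies $\|P_i\|_{L^p(X)}\lesssim\|P\|_{L^p(X)}$.

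For $j\in\Gamma_i$ we have $j\in J_a$ if and only if $|j_i|<a$. So $\mathcal CP$ is at most the sum over $i$ of the Carleson operator in the variable $y_i$ applied to $P_i$. Another application of (a) completes the proof.
\end{proof}

For a function $w$ on $\Z_m^D$ let $w^\sharp(y)=w(\lfloor my\rfloor)$, $y\in[0,1)^D$, with the integer part taken in each coordinate.

\begin{lemma}\label{discrete}
For finitely many functions $w_{\theta,k}$ on $\Z_{m_k}^D$,
$$
\big\|(\mathcal C_{m_k}w_{\theta,k})^\sharp\big\|_{L^p(\T^D;X)}\lesssim\big\|w_{\theta,k}^\sharp\big\|_{L^p(\T^D;X)} .
$$
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$, and let
$$
\kappa_m(y)=\prod_{i\in D}\sum_{j\in\Z}\chi(j/m)e(jy_i).
$$
By Poisson summation, $|\kappa_m(y)|\lesssim\prod_im(1+m\operatorname{dist}(y_i,\Z))^{-2}$. This majorant changes by at most a constant factor when each $y_i$ is moved by at most $1/m$.

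Let $\mathcal M$ be the composition of the Hardy--Littlewood maximal operators in the $|D|$ variables. Given $w$ on $\Z_m^D$, put
$$
P(y)=m^{-|D|}\sum_zw(z)\kappa_m(y-z/m).
$$
Then $|P|\lesssim\mathcal Mw^\sharp$, and $\hat P(j)=\hat w(j)$ for $j\in[0,m)^D$. For $a<m$, the partial sum of $P$ over $J_a$ is unchanged by convolution with $\kappa_m$. Hence
$$
\mathcal C_mw(z)\le(|\kappa_m|*\mathcal CP)(z/m),
$$
and so $(\mathcal C_mw)^\sharp\lesssim\mathcal M\mathcal CP$. Both pointwise bounds are uniform in $m$. The lemma now follows from (a) and Lemma \ref{torus}.
\end{proof}

\subsection{The square function}
For an $\F_{k+1}$-measurable function $v$ on $G^d$, let $\mathcal C^{(k)}v$ be the result of applying $\mathcal C_{m_k}$ in the digits $(x^i_k)_{i\in D}$, with everything else frozen.

\begin{lemma}\label{square}
If each $v_{\theta,k}$ is $\F_{k+1}$-measurable, then
$$
\big\|\mathcal C^{(k)}v_{\theta,k}\big\|_{L^p(G^d;X)}\lesssim\|v_{\theta,k}\|_{L^p(G^d;X)} .
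$$
\end{lemma}

\begin{proof}
For $y\in[0,1)^D$ let $v^y_{\theta,k}$ be obtained from $v_{\theta,k}$ by replacing the digit $x^i_k$ with $x^i_k+\lfloor m_ky_i\rfloor\in\Z_{m_k}$, for all $i\in D$. The vectors $(v_{\theta,k})_\theta$ and $(v^y_{\theta,k})_\theta$ are $\F_{k+1}$-measurable and have the same conditional distribution given $\F_k$.

Let $\epsilon_k$ be independent random signs, and adjoin $\epsilon_0,\dots,\epsilon_{k-1}$ to $\F_k$. Let $d_k$ be the array whose $k$-th column is $(\epsilon_kv_{\theta,k})_\theta$ and whose other columns vanish. Define $d_k'$ in the same way from $v^y$. These sequences satisfy the hypothesis of (c), so
\begin{equation}\label{tangent}
\|v^y\|_{L^p(G^d;X)}\approx\|v\|_{L^p(G^d;X)}
\end{equation}
uniformly in $y$. The same holds for the array $\tilde v_{\theta,k}=\mathcal C^{(k)}v_{\theta,k}$.

For fixed $x$, the function $y\mapsto v^y_{\theta,k}(x)$ equals $w_{\theta,k}^\sharp$ for some $w_{\theta,k}$ on $\Z_{m_k}^D$. Since $\mathcal C_{m_k}$ commutes with translations, $y\mapsto\tilde v^y_{\theta,k}(x)$ equals $(\mathcal C_{m_k}w_{\theta,k})^\sharp$. Using \eqref{tangent} twice, and Lemma \ref{discrete} for each $x$, we obtain
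$$
\|\tilde v\|^p_{L^p(X)}\lesssim\iint\|\tilde v^y(x)\|_X^p\,dy\,dx\lesssim\iint\|v^y(x)\|_X^p\,dy\,dx\lesssim\|v\|^p_{L^p(X)}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{tree}]
By \eqref{proj}, the functions
$$
v_{\theta,k}=\one_{k<\tau_\theta}\overline{\Psi_{\theta^{(k+1)}}}\,\Delta_k(\theta)
$$
are $\F_{k+1}$-measurable. We claim that
\begin{equation}\label{RC}
\one_{k<\tau_\theta}R_k(\theta)=\mathcal C^{(k)}v_{\theta,k}.
\end{equation}
Indeed, let $\xi\in\omega_{k+1}(\theta)$ have $k$-th digit $j$. Then $\overline{\psi_{\theta^{(k+1)}}}\psi_\xi$ is $e(jx_k/m_k)$ times a function of the earlier digits. For $n\in\omega_{k+1}(\theta)$, we have $\xi\in L_k(n)$ exactly if $j<n_k$, and $\xi\in\omega_k(n)$ exactly if $j=n_k$. As $\one_{k<\tau_\theta}$ is $\F_k$-measurable, \eqref{RC} follows.

By \eqref{mds}, the sequences $\one_{k<\tau_\theta}\overline{\Psi_\theta}\Delta_k(\theta)$ and $\one_{k<\tau_\theta}\overline{\Psi_\theta}T_k(\theta)$ are martingale differences. Applying (b) to both, and then \eqref{own} and \eqref{RC}, gives
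$$
\|N_\theta\|_{L^p(\ell^q)}\lesssim\|v_{\theta,k}\|_{L^p(X)}+\|\mathcal C^{(k)}v_{\theta,k}\|_{L^p(X)} .
$$
By Lemma \ref{square} this is $\lesssim\|v_{\theta,k}\|_{L^p(X)}$. By (b) once more, the last norm is comparable to $\|F_\theta\|_{L^p(\ell^q)}$.
\end{proof}

\section{$L^p$-bounds: Proof of Theorem \ref{model}}\label{secLp}

We argue by downward induction on $|D|$, for all exponents simultaneously. So assume that Theorem \ref{model} holds for all pairs whose union strictly contains $D$. If $D=[d]$, this assumption is void and $Z=0$. In either case \eqref{Z} shows that for every $1<s<\infty$ and all sufficiently large $r$, including $r=\infty$,
\begin{equation}\label{VZ}
\|V_r(Z)\|_s\lesssim\|f\|_s .
\end{equation}

\begin{lemma}\label{coeff}
For every $1<p<\infty$ and all sufficiently large $r$, depending only on $p$, we have $\|V_r(g)\|_p\lesssim\|f\|_p$.
\end{lemma}

\begin{proof}
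Let $\omega\in\Om_l$ and $n=\min\omega$. For $k\ge l$ we have $\Pi_\omega\Pi_{\omega_k(n)}=\Pi_\omega$. We apply $\Pi_\omega$ to the definition of $U_k(n)$ and sum over $l\le k<K$. The sum telescopes, and gives
$$
g_\omega=\Pi_\omega\Big(g_{\omega_*}+\sum_{l\le k<K}U_k(n)\Big).
$$
The sum in parentheses is at most $Z_{\omega_*}+Z_\omega$ in absolute value. Thus
$$
|g_\omega|\le\E_l\big(|g_{\omega_*}|+2V_\infty(Z)\big).
$$
The function $g_{\omega_*}$ is $\E_Kf$ if $D=[d]$, and zero otherwise. Doob's inequality and \eqref{VZ} now yield
\begin{equation}\label{sup}
\|V_\infty(g)\|_s\lesssim\|f\|_s,\qquad1<s<\infty .
\end{equation}

For $r>3$ we have $V_r(g)\le V_3(g)^{3/r}V_\infty(g)^{1-3/r}$. Let $f=\one_H$. Proposition \ref{antichain}, estimate \eqref{sup} and H\"older's inequality for weak Lebesgue spaces give
$$
\|V_r(g)\|_{s_r,\infty}\lesssim|H|^{1/s_r},\qquad\frac1{s_r}=\frac3{2r}+\Big(1-\frac3r\Big)\frac1s .
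$$
We use this with $s=(1+p)/2$ and with $s=2p$. If $r$ is large, the two resulting exponents $s_r$ lie on opposite sides of $p$. The map $f\mapsto V_r(g)$ is sublinear, so the lemma follows from the Stein--Weiss interpolation theorem for restricted weak type \cite{StW}.
\end{proof}

Fix $p$, and take $r$ so large that Lemma \ref{coeff} holds and \eqref{VZ} holds with $s=p$. Let $q=2r$, and choose the stopping times from Proposition \ref{select}. Since $V_q(g)\le V_r(g)$, Proposition \ref{tree}, estimate \eqref{sel2} and the Cauchy--Schwarz inequality give
\begin{align*}
\|W^{1/q}\|_p&\lesssim\|V_r(g)\|_p+\|F_\theta\|_{L^p(\ell^q)}\\
&\lesssim\|V_r(g)\|_p+\|W^{1/q}\|_p^{1/2}\,\|V_r(g)+V_r(Z)\|_p^{1/2}\\
&\lesssim\|f\|_p+\|W^{1/q}\|_p^{1/2}\,\|f\|_p^{1/2}.
\end{align*}
The function $W$ is bounded, since it is built from finitely many Vilenkin polynomials. We may therefore absorb the last term, and obtain $\|W^{1/q}\|_p\lesssim\|f\|_p$. By \eqref{sel1},
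$$
\|V_q(Y)\|_p\lesssim\|f\|_p .
$$
This closes the induction. Theorem \ref{model}, and with it Theorem \ref{main}, is proved. \qed

\end{document}
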